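# Dimension drop for harmonic measure on conformal fractals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Volberg's conjecture that harmonic measure on every conformal Cantor repeller in the plane has dimension strictly smaller than that of the repeller. This follows from a dichotomy that holds in all dimensions. If $K\subset\mathbb R^n$ is Ahlfors $s$-regular and conformally self-similar, then either $s=n-1$ and an open piece of $K$ is conformally equivalent to a piece of a hyperplane, or harmonic measure on $K$ has dimension less than $s$. The theorem covers conformal expanding repellers, self-conformal sets with the open set condition, and limit sets of convex cocompact Kleinian groups.

## 1. Introduction

When is the harmonic measure $\omega_\Omega$ of a domain $\Omega\subset\mathbb R^n$ absolutely continuous with respect to Hausdorff measure on the boundary? Akman, Azzam and Mourgoglou [AAM], building on [AHM+], answered this in codimension one for domains whose complement has uniformly large $(n-1)$-content. On a set of finite $\mathcal H^{n-1}$-measure, absolute continuity holds exactly when harmonic measure lives on countably many Lipschitz graphs. They point out that their results fail for boundaries of dimension $s<n-1$.

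For such boundaries the natural comparison is with $\mathcal H^s$. On a fractal one expects a strong form of singularity called *dimension drop*: $\dim\omega_\Omega<s$, where $\dim\omega_\Omega$ is the least Hausdorff dimension of a set of full harmonic measure.

The basic case is the following. Let $D_1,\dots,D_k$, $k\ge2$, be topological discs with disjoint closures contained in a topological disc $D\subset\mathbb C$. Let $f$ map each $D_i$ conformally onto $D$. The set $J=\bigcap_m f^{-m}(D)$ is a *Cantor repeller*.

**Conjecture** (Volberg; see [V3, §2] and the introduction of [BZ]). For every Cantor repeller $J$, $\dim\omega_{\mathbb C\setminus J}<\dim_H J$.

### Previous results

The theorem of Jones and Wolff [JW] settles the case $\dim_HJ>1$. Carleson's work [Ca] settles $\dim_H J=1$ (see [V3, §2]). Below dimension one, the conjecture was known in special cases:

- linear repellers, and repellers lying on a line or an analytic curve (Makarov–Volberg [MV], Volberg [V1, V2], Urbański–Zdunik [UZ]);
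- Julia sets of polynomials (Zdunik [Zd]).

Batakis [Ba] and Batakis–Zdunik [BZ] treated some non-homogeneous piecewise linear constructions.

A second line of work assumes only that the boundary $K$ is *$s$-regular*, meaning that $\mathcal H^s(K\cap B(x,r))\approx r^s$ for $x\in K$ and $0<r\le\operatorname{diam}K$. Azzam [Az] proved dimension drop for $s>n-1$, and for uniformly non-flat boundaries with $s$ close enough to $n-1$. Cai and Tolsa [CT] quantified the latter result. Tolsa [To] proved it for subsets of a $C^1$ hypersurface with $n-\frac32\le s<n-1$.

Regularity alone cannot give the conjecture. David, Jeznach and Julia [DJJ] found planar $s$-regular sets of small dimension with $\omega\approx\mathcal H^s$. Cai, Jeznach and Tolsa [CJT] recently did so for every $s\in(0,1)$.

### Results

A *conformal map* is a smooth injective map $\varphi$ from a domain in $\mathbb R^n$ into $\mathbb R^n$ whose derivative is a positive multiple $|\varphi'|$ of an orthogonal matrix. It is holomorphic or antiholomorphic if $n=2$, and Möbius if $n\ge3$.

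**Definition 1.1.** A compact set $K\subset\mathbb R^n$ is *conformally self-similar* if there are an open ball $B$ centred on $K$ and a constant $C$ with the following property. For all $x\in K$ and $0<r\le\operatorname{diam}K$ there is a conformal map $\varphi:B\to B(x,r)$ such that
$$\varphi^{-1}(K)=K\cap B,\qquad C^{-1}r\le|\varphi'|\le Cr .$$

**Theorem 1.2.** *Let $n\ge2$ and $s>n-2$. Let $K\subset\mathbb R^n$ be compact, $s$-regular and conformally self-similar, with $B$ as above. Exactly one of the following holds.*

**(a)** *$s=n-1$, and $K\cap B=\psi^{-1}(H)$ for a conformal map $\psi:B\to\mathbb R^n$ and a hyperplane $H$.*

**(b)** *There is $\tau>0$ such that, for every domain $\Omega\subset\mathbb R^n\setminus K$, the measure $\omega_\Omega|_K$ is carried by a Borel set of packing dimension, and hence Hausdorff dimension, at most $s-\tau$. In particular $\omega_\Omega|_K\perp\mathcal H^s|_K$.*

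If $s\le n-2$, then $K$ is polar and carries no harmonic measure.

**Corollary 1.3.** *The conjecture is true. More generally, (b) holds for each of the following sets $K$, provided $s=\dim_HK>n-2$.*

1. *A mixing conformal expanding repeller in $\mathbb C$, unless a relatively open part of it is an analytic arc.*
2. *A self-conformal set in $\mathbb R^n$ with the open set condition, unless a relatively open part of it is an analytic hypersurface.*
3. *The limit set $K\subset\mathbb R^n$ of a convex cocompact Kleinian group, unless it is a round $(n-1)$-sphere.*

The constant $\tau$ comes from compactness and is not explicit.

### Method

If (b) fails, a blow-up produces a function $V\ge0$ that vanishes on $K$ and satisfies $\Delta V=R\,\mathcal H^s|_K$ with $R$ real-analytic. This step uses the square-root sums of Bourgain [Bo] and Batakis [Ba], together with compactness in the spirit of [Az, To].

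Composing $V$ with the symmetries of $K$ gives further solutions, with other analytic densities $R$. Volberg observed that nonlinearity leads in this way to pairs of harmonic functions with a real-analytic boundary ratio. He ruled out such pairs on a line by using the complementary intervals [V2, V3].

We study the vector space of *all* densities $R$ that occur. There are two cases.

- If this space misses some Taylor jet, its elements satisfy a constant-coefficient differential equation in linearizing coordinates. This forces the symmetries to be similarities, and unique continuation gives a contradiction (§6).
- If it realizes all jets, we obtain an integral identity for every smooth odd kernel of homogeneity $3-n$. Testing it on a primitive of the fundamental solution shows that the blow-up of $V$ has integral zero along every segment joining two points of the blow-up of $K$. That set is then convex, which is impossible in fractional dimension (§7).

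## 2. Preliminaries

Throughout,
$$\alpha=s-n+2>0,\qquad \beta=s-\tfrac{n-2}{2}.$$
Let $\Gamma$ be the fundamental solution with $\Delta\Gamma=\delta_0$. Thus $\Gamma(z)=\frac1{2\pi}\log|z|$ if $n=2$, and $\Gamma(z)=-c_n|z|^{2-n}$ if $n\geq 3$. We use four standard facts.

**(F1)** A bounded sequence of conformal maps on a ball, with $C^{-1}\le|\varphi_j'|\le C$, has a subsequence converging in $C^\infty_{\rm loc}$ to a conformal map.

**(F2)** Let $\varphi:U'\to U$ be conformal, and suppose $\Delta u=\nu$ is a measure in $U$. Put $u^\varphi=|\varphi'|^{(n-2)/2}\,u\circ\varphi$ and $\varphi^*\nu(X)=\nu(\varphi(X))$. The Kelvin transformation rule is $\Delta u^\varphi=|\varphi'|^{-(n-2)/2}\varphi^*\nu$. If $F'=\varphi^{-1}(F)$, then $\varphi^*(\mathcal H^s|_F)=|\varphi'|^s\,\mathcal H^s|_{F'}$. Hence
$$\Delta u=R\,\mathcal H^s|_F\quad\Longrightarrow\quad\Delta u^\varphi=|\varphi'|^\beta\,(R\circ\varphi)\,\mathcal H^s|_{F'}.$$

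**(F3)** If $v$ is subharmonic near $\overline{B(x,r)}$ and $v(x)=0$, its mean over $\partial B(x,r)$ is a dimensional constant times $\int_0^r\Delta v(B(x,t))\,t^{1-n}dt$. Its mean over $B(x,r)$ is no larger.

**(F4)** Let $\sigma$ be a compactly supported measure with $\sigma(B(x,r))\lesssim r^s$. Since $s>n-2$,
$$\sup_x\int_{B(x,\varepsilon)}(1+|\Gamma(x-y)|)\,d\sigma(y)\to0\qquad(\varepsilon\to0).$$
So $\Gamma*\sigma$ is continuous. Suppose also that $\sigma$ is supported in a subspace $E$, and that $k(x,y)$, $x,y\in E$, is smooth off the diagonal and locally satisfies
$$|\partial_x^\gamma k(x,y)|\lesssim|x-y|^{N-|\gamma|}(1+|\Gamma(x-y)|)\qquad(|\gamma|\le N).$$
Then $\int k(x,y)\,d\sigma(y)$ is $C^N$ in $x\in E$ and can be differentiated under the integral sign. To see this, cut $k$ off smoothly at distance $\varepsilon$ from the diagonal and let $\varepsilon\to0$.

Alternatives (a) and (b) exclude each other, because harmonic measure on a smooth piece of boundary has a positive density. So we must show that (a) holds whenever (b) fails.

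## 3. Reduction to a free boundary problem

Let $K$ be as in Theorem 1.2, and let $\mu=\mathcal H^s|_K$. Write $B=B(x_0,4r_0)$ and $U_0=B(x_0,r_0)$.

**Proposition 3.1.** *If (b) fails, there are a continuous function $V$ and a positive real-analytic function $R_0$ on $U_0$ such that*
$$V\ge0,\qquad V=0\ \text{ on }K\cap U_0,\qquad\Delta V=R_0\,\mu\ \text{ in }U_0.\tag{3.1}$$

*Proof.* We assume that no such pair exists, and prove (b).

By [HK] there are $\rho\in(0,1)$ and nested finite Borel partitions $\mathcal D_k$ of $K$, $k\ge0$, with the following property. Each $Q\in\mathcal D_k$ has diameter at most $C\rho^k$ and contains $K\cap B_Q$, where $B_Q$ is a ball of radius $c\rho^k$ centred on $K$. In particular $\mu(Q)\approx\rho^{ks}$.

**Claim.** *There is an integer $m\ge1$ with the following property. Let $k\ge m$ and $Q\in\mathcal D_k$, and let $\nu$ be a finite measure on $K$ with $\nu(Q)>0$. Suppose that $\nu=\Delta G$ in $B_Q$, where $G\ge0$ is continuous and vanishes on $K\cap B_Q$. Then*
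$$\sum_{Q'\in\mathcal D_{k+m},\,Q'\subset Q}\left|\frac{\nu(Q')}{\nu(Q)}-\frac{\mu(Q')}{\mu(Q)}\right|\ge\frac1m.\tag{3.2}$$

Suppose not. For each $m=j$ choose a counterexample $k_j,Q_j,\nu_j,G_j$, normalized so that $\nu_j(Q_j)=\mu(Q_j)$. Put $\ell_j=\rho^{k_j}$, and take $\varphi_j:B\to B_{Q_j}$ from Definition 1.1. By (F1) we may assume that $\psi_j=(\varphi_j-\varphi_j(x_0))/\ell_j$ converges to a conformal map $\psi$.

Let $f\in C_c^\infty(B)$. The function $f\circ\varphi_j^{-1}$, extended by zero, is supported in $B_{Q_j}$ and has Lipschitz constant $O(1/\ell_j)$. Approximate it by a constant on each cube of $\mathcal D_{k_j+j}$. Since (3.2) fails,
$$\ell_j^{-s}\left|\int f\circ\varphi_j^{-1}\,d(\nu_j-\mu)\right|\le C_f\,(j^{-1}+\rho^j)\to0 .$$
Also $\ell_j^{-s}\varphi_j^*\mu=|\psi_j'|^s\mu$ in $B$. Therefore $\ell_j^{-s}\varphi_j^*\nu_j\to|\psi'|^s\mu$ weakly in $B$.

The functions $V_j=\ell_j^{-\beta}G_j^{\varphi_j}$ are nonnegative and subharmonic in $B$, and they vanish on $K\cap B$. By (F2),
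$$\Delta V_j=|\psi_j'|^{-(n-2)/2}\,\ell_j^{-s}\varphi_j^*\nu_j\longrightarrow|\psi'|^\beta\mu\quad\text{weakly in }B .$$
For $r\le2r_0$, (F3) and Fubini's theorem give
$$\int_{U_0}\left(\frac1{|B(x,r)|}\int_{B(x,r)}V_j\right)d\mu(x)\lesssim\Delta V_j(B(x_0,3r_0))\int_0^rt^{s+1-n}dt\lesssim r^\alpha,\tag{3.3}$$
uniformly in $j$.

Taking $r=2r_0$ shows that $V_j$ is bounded in $L^1(U_0)$. So a subsequence converges in $L^1_{\rm loc}(U_0)$ to a subharmonic function $V\ge0$ with $\Delta V=|\psi'|^\beta\mu$. By (F4), $V$ is continuous. Letting $j\to\infty$ and then $r\to0$ in (3.3) shows that $V=0$ $\mu$-almost everywhere, hence everywhere on $K\cap U_0$. Thus $V$ satisfies (3.1), contrary to our assumption. This proves the claim.

We now prove (b). By the maximum principle we may assume that $\Omega$ is a component of $\mathbb R^n\setminus K$. It is Wiener regular, because $K$ is $s$-regular with $s>n-2$. Away from the pole, its Green function $G$, extended by zero, is continuous and satisfies $\Delta G=\omega$. So the claim applies to $\nu=\omega$ for all $k\ge k_0$, for some $k_0$.

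Probability vectors $a,b$ satisfy $\|a-b\|_1^2\le8\left(1-\sum_i\sqrt{a_ib_i}\right)$. Choose $\tau\in(0,s)$ with $1-\frac1{8m^2}\le\rho^{m\tau}$. This choice depends only on $K$. Put $\delta_i=\rho^{k_0+im}$. Iterating (3.2) gives
$$\sum_{Q\in\mathcal D_{k_0+im}}\sqrt{\omega(Q)\mu(Q)}\lesssim\delta_i^\tau .$$

Let $X_i$ be the union of the cubes in $\mathcal D_{k_0+im}$ with $\omega(Q)\ge\delta_i^{s-\tau}$. There are at most $\delta_i^{\tau-s}$ of them. Each other cube satisfies $\omega(Q)\lesssim\delta_i^{-\tau/2}\sqrt{\omega(Q)\mu(Q)}$, so $\omega(K\setminus X_i)\lesssim\delta_i^{\tau/2}$. By the Borel–Cantelli lemma, $\omega|_K$ is carried by $\bigcup_l\bigcap_{i\ge l}X_i$. Each set $\bigcap_{i\ge l}X_i$ has upper box dimension at most $s-\tau$. This proves (b). ∎

## 4. The case $s\ge n-1$

This range is close to [Az]. We give a direct argument.

**Proposition 4.1.** *If (3.1) has a solution and $s\ge n-1$, then (a) holds.*

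*Proof.* By (F3) and the sub-mean value inequality, for $x\in K$ near $x_0$ and small $r$,
$$\sup_{B(x,r)}V\approx r^\alpha.\tag{4.1}$$
Choose $y$ near $x_0$ with $V(y)>0$, and let $z\in K$ be a nearest point to $y$. Then $V$ is positive and harmonic in $B(y,|y-z|)$. Hopf's lemma gives $\sup_{B(z,r)}V\gtrsim r$ for small $r$. Hence $\alpha\le1$, and so $s=n-1$.

By (4.1) and interior estimates, $V$ is Lipschitz near $x_0$, and
$$M=\limsup_{y\to x_0,\ y\notin K}|\nabla V(y)|\in(0,\infty).$$
Choose $y_j\to x_0$ outside $K$ with $|\nabla V(y_j)|\to M$. Let $x_j\in K$ be a nearest point to $y_j$, and put $r_j=|y_j-x_j|$. Along a subsequence,
$$\frac{K-x_j}{r_j}\to K_\infty,\qquad \frac{V(x_j+r_j\,\cdot)}{r_j}\to V_\infty,\qquad \frac{y_j-x_j}{r_j}\to y_\infty\notin K_\infty .$$
The sets converge locally in the Hausdorff sense, and the functions converge locally uniformly. The set $K_\infty$ is $(n-1)$-regular. The function $V_\infty\ge0$ vanishes on $K_\infty$ and is harmonic elsewhere. Off $K_\infty$ it satisfies $|\nabla V_\infty|\le M$, with equality at $y_\infty$.

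By the maximum principle, $V_\infty$ equals a nonconstant affine function $l$ on the component $W$ of $\mathbb R^n\setminus K_\infty$ containing $y_\infty$. We have $W\subset\{l>0\}$ and $\partial W\subset\{l=0\}$. So $W=\{l>0\}$, and $K_\infty$ contains the hyperplane $\partial W$.

Take a density point of $\partial W$ for the measure $\mathcal H^{n-1}|_{K_\infty}$. By lower regularity, the blow-ups of $K_\infty$ at this point converge to a hyperplane $H$. A diagonal argument gives $z_j\in K$ and $t_j\to0$ such that $K_j=(K-z_j)/t_j\to H$.

Take $\varphi_j:B\to B(z_j,t_j)$ from Definition 1.1. By (F1), a subsequence of $\psi_j=(\varphi_j-z_j)/t_j$ converges to a conformal map $\psi$. The inverses converge locally uniformly on $\psi(B)$. Passing to the limit in $\psi_j^{-1}(K_j)=K\cap B$ gives $\psi^{-1}(H)=K\cap B$. ∎

## 5. Models and admissible densities

From now on $n-2<s<n-1$, so $0<\alpha<1$.

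A *model* is a pair $(U,F)$, where $U$ is a domain and $F\subset U$ is nonempty and relatively closed, with the following properties. Here $\mu=\mathcal H^s|_F$.

- **(M1)** $\mu(B(x,r))\approx r^s$ for $x\in F$ and small $r$, locally uniformly in $U$.
- **(M2)** For every open $W\subset U$ meeting $F$ there is a conformal map $\varphi:U\to W$ with $\varphi^{-1}(F)=F$.
- **(M3)** There is a continuous $V\ge0$ on $U$ that vanishes on $F$ and satisfies $\Delta V=R_0\mu$, with $R_0$ positive and real-analytic.

The restriction of a model to a subdomain meeting $F$ is a model. By (F2), so is any conformal image of a model.

If (b) fails, then $(U_0,K\cap U_0)$ is a model by Proposition 3.1. So the following result completes the proof of Theorem 1.2.

**Theorem 5.1.** *There is no model with $n-2<s<n-1$.*

In §§5–7 we assume that a model exists and derive a contradiction.

### Linearization

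Start with a model $(U_0,F_0)$. Choose a ball $U\Subset U_0$ centred on $F_0$, and put $F=F_0\cap U$. Let $\mathcal G$ be the set of orientation-preserving conformal maps $\varphi:U\to U$ such that
$$\varphi^{-1}(F)=F,\qquad|\varphi'|\le\tfrac12,\qquad\varphi(U)\Subset U .$$
Then
$$\text{every open }W\subset U\text{ meeting }F\text{ contains }\overline{\varphi(U)}\text{ for some }\varphi\in\mathcal G.\tag{5.1}$$
Indeed, apply (M2) in $U_0$ to a very small ball in $W$ centred on $F$. A conformal map on $U_0$ with small image has small derivative on $U$. For $n=2$ this is Cauchy's estimate. For $n\ge3$ it follows from bounded distortion, since the pole lies outside $U_0$. If $\varphi$ reverses orientation, use $\varphi\circ\varphi$.

Each $\varphi\in\mathcal G$ has an attracting fixed point $x_\varphi\in F$. By (5.1) these points are dense in $F$. Write
$$A=D\varphi(x_\varphi)=\lambda O,\qquad 0<\lambda<1,\quad O\text{ orthogonal}.$$
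By compactness of the orthogonal group, $O^m\to I$ along some sequence $m\to\infty$. We call this a *return sequence*.

Near $x_\varphi$ there is a conformal map $L=L_\varphi$ with
$$L(x_\varphi)=0,\qquad DL(x_\varphi)=I,\qquad L\circ\varphi=A\circ L.$$
This is Koenigs' theorem for $n=2$, and the normal form of a loxodromic Möbius map for $n\ge3$. The formula $L=A^{-m}\circ L\circ\varphi^m$ extends $L$ to a conformal map on $U$, and
$$L=\lim_{m\to\infty}A^{-m}(\varphi^m-x_\varphi).\tag{5.2}$$
We call the model $(U',F')=(L(U),L(F))$ the *chart of $\varphi$*. It satisfies $AU'\subset U'$ and $A^{-1}F'\cap U'=F'$.

**Lemma 5.2.** *In the chart of $\varphi$, put $\widehat F=\bigcup_{m\ge0}A^{-m}F'$ and $\widehat\mu=\mathcal H^s|_{\widehat F}$. Then $\widehat F$ is closed and $s$-regular at all scales, $A\widehat F=\widehat F$, and $\widehat F\cap U'=F'$. The function*
$$\widehat V(x)=\int\big[\Gamma(x-y)-\Gamma(y)\big]\,d\widehat\mu(y)$$
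*is continuous and nonnegative on $\mathbb R^n$. It satisfies $\Delta\widehat V=\widehat\mu$ and $\{\widehat V=0\}=\widehat F$.*

*Proof.* The sets $A^{-m}U'$ increase to $\mathbb R^n$, and $\widehat F\cap A^{-m}U'=A^{-m}F'$. The assertions about $\widehat F$ follow from this and from (M1) near $0$.

The integrand is $O(|y|^{1-n})$ at infinity, and $s<n-1$. With (F4), this shows that $\widehat V$ is well defined and continuous, and that $\Delta\widehat V=\widehat\mu$.

Take $V$ and $R_0$ from (M3) in this chart. Take $\chi\in C_c^\infty(U')$ equal to $1$ near $0$. Near $0$, the function $V$ differs from $\Gamma*(\chi R_0\widehat\mu)$ by a harmonic function. Since $V(0)=0$, a change of variables gives
$$\lambda^{-m\alpha}V(A^mx)=\int\big[\Gamma(x-y)-\Gamma(y)\big](\chi R_0)(A^my)\,d\widehat\mu(y)+O(\lambda^{m(1-\alpha)}).$$
The right side tends to $R_0(0)\widehat V(x)$. Hence $\widehat V\ge0$, and $\widehat V=0$ on $\widehat F$.

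A closed set of zero $\mathcal H^{n-1}$-measure has connected complement. Since $\widehat V\not\equiv0$, the minimum principle gives $\widehat V>0$ off $\widehat F$. ∎

### Differentiating along $F$

**Lemma 5.3.** *We may assume that $F$ lies in a linear subspace $E$, equal to $\mathbb R^n$ or to a hyperplane, with the following property.*

**(T)** *If a $C^1$ function on a relatively open set $W\subset E$ vanishes on $F\cap W$, then so does its gradient along $E$.*

*Proof.* Suppose (T) fails for $E=\mathbb R^n$. Since fixed points are dense in $F$, some $C^1$ function vanishes on $F$ near a point $x_\varphi$ and has nonzero gradient there. Let $h$ be this function in the chart of $\varphi$.

For $y\in F'$ we have $h(A^my)=0$ for large $m$. Dividing by $\lambda^m$ and passing to the limit along a return sequence gives $\nabla h(0)\cdot y=0$. So $F'$ lies in a hyperplane $E$.

Start the construction of $U$, $F$ and $\mathcal G$ again from the model $(U',F')$. Now (T) holds in $E$. Otherwise a nonempty relatively open part of $F$ would lie in a $C^1$ manifold of dimension $n-2<s$, contrary to (M1). ∎

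By induction, if a $C^k$ function on $W\subset E$ vanishes on $F\cap W$, then so do all its derivatives of order at most $k$. In particular,
$$\text{a real-analytic function on the ball }E\cap U\text{ that vanishes on }F\text{ is identically zero.}\tag{5.3}$$
Applying (5.3) to the component of $\varphi$ normal to $E$ gives $\varphi(E\cap U)\subset E$ for all $\varphi\in\mathcal G$. Hence $AE=E$, and $L_\varphi(E\cap U)\subset E$ by (5.2). So in every chart we have $\widehat F\subset E$, and $F'$ has property (T).

### Admissible densities

Call a real-analytic function $R$ on $U$ *admissible* for a model $(U,F)$ if there is a continuous function $u$ on $U$ with
$$u=0\ \text{ on }F,\qquad\Delta u=R\,\mathcal H^s|_F .$$
No sign is imposed, so the admissible functions form a vector space. By (F2), a conformal map $\varphi$ from one model into another, which pulls back one set to the other, takes an admissible $R$ to the admissible function $|\varphi'|^\beta\,R\circ\varphi$. By Lemma 5.2, the constant $1$ is admissible in every chart.

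For $x\in E\cap U$, let $r_N(x)$ be the dimension of the space of $N$-jets at $x$ of the restrictions $R|_E$, with $R$ admissible.

**Lemma 5.4.** *For each $N$, the function $r_N$ is constant on $E\cap U$.*

*Proof.* For $\varphi\in\mathcal G$, the map $R\mapsto|\varphi'|^\beta R\circ\varphi$ induces an isomorphism from $N$-jets on $E$ at $\varphi(x)$ to $N$-jets on $E$ at $x$. Hence $r_N(x)\ge r_N(\varphi(x))$.

Let $r=\max r_N$. Some $r\times r$ minor formed from the jets of $r$ admissible functions is a nonzero real-analytic function on $E\cap U$. By (5.3) it is nonzero at some point of $F$. By (5.1) there is $\varphi\in\mathcal G$ such that it has no zero on $\varphi(E\cap U)$. Then $r_N(x)\ge r_N(\varphi(x))=r$ for all $x\in E\cap U$. ∎

By conformal invariance, the rank in each chart has the same constant value on $L_\varphi(E\cap U)$. We say that *all jets occur* if, for every $N$, $r_N$ is the dimension of the space of all $N$-jets on $E$. Otherwise *some jet is missing*. We exclude both cases.

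## 6. The case where some jet is missing

**Lemma 6.1.** *In the chart of each $\varphi\in\mathcal G$ there is a nonzero homogeneous constant-coefficient operator $P(\partial)$ on $E$ such that $P(\partial)(R|_E)=0$ on $L_\varphi(E\cap U)$ for every admissible $R$.*

*Proof.* Let $\mathcal P_k$ be the space of homogeneous polynomials $p$ of degree $k$ on $E$ such that $R|_E=p+O(|x|^{k+1})$ at $0$ for some admissible $R$. Then $r_N=\sum_{k\le N}\dim\mathcal P_k$ for every $N$. So there is an $N$ for which $\mathcal P_N$ is a proper subspace of the homogeneous polynomials of degree $N$. Choose a nonzero $P$, homogeneous of degree $N$, such that $P(\partial)$ annihilates $\mathcal P_N$. It then annihilates $\mathcal P=\mathcal P_0\oplus\dots\oplus\mathcal P_N$.

Let $p\in\mathcal P_k$ come from $R$. The functions $\lambda^{-km}R\circ A^m$ are admissible. Along a return sequence, their restrictions to $E$ converge to $p$ in $C^\infty_{\rm loc}$. A linear space of $N$-jets is closed. So at every $x\in L_\varphi(E\cap U)$, the $N$-jet of $p$ is the jet of an admissible function.

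The $N$-jets at $x$ of elements of $\mathcal P$ form a space of dimension $\dim\mathcal P=r_N$. By Lemma 5.4 they are therefore *all* the admissible jets at $x$. Hence $P(\partial)(R|_E)(x)=0$ for every admissible $R$. ∎

**Lemma 6.2.** *For all $\varphi,\psi\in\mathcal G$, the map $g=L_\psi\circ L_\varphi^{-1}$ is the restriction of a similarity.*

*Proof.* Since $1$ is admissible in the chart of $\psi$, the function $|g'|^\beta$ is admissible in the chart of $\varphi$. By Lemma 6.1,
$$P(\partial)\,|g'|^\beta=0\quad\text{on a nonempty open subset of }E,\tag{6.1}$$
with $P\ne0$ homogeneous of some degree $N$. The map $g^{-1}$ satisfies an equation of the same kind.

*Case $n\ge3$.* Suppose $g$ is not a similarity. Then $|g'(x)|=c|x-a|^{-2}$. The pole $a$ lies in $E$, because $g$ preserves $E\cup\{\infty\}$. Put $d=\dim E$. After a translation, (6.1) says that $P(\partial)|x|^{-t}=0$ on an open set, where $t=2\beta>n-2\ge d-2$.

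Differentiation gives
$$P(\partial)|x|^{-t}=|x|^{-t-2N}\Big(P(x)\prod_{j=0}^{N-1}(-t-2j)+|x|^2q(x)\Big)$$
for some polynomial $q$. Hence $P=|x|^2P_1$ for a polynomial $P_1$. Now $\Delta_E|x|^{-t}=t(t+2-d)|x|^{-t-2}$, and the coefficient is nonzero. So $P_1(\partial)|x|^{-t-2}=0$. Repeating the argument shows that $P$ is divisible by every power of $|x|^2$, which is impossible.

*Case $n=2$.* Here $g$ is holomorphic. Fix $z_0\in L_\varphi(E\cap U)$. We first show that $|g'|^t=|f|$ near $z_0$ for an entire function $f$, where $t=\beta$ if $E$ is a line and $t=\beta/2$ if $E=\mathbb C$.

If $E$ is a line, we may take $E=\mathbb R$. Then $g'$ is real on $E$. Let $f=(\pm g')^\beta$ be the branch that is positive on $E$ near $z_0$. By (6.1), $f$ is a polynomial.

If $E=\mathbb C$, let $f$ be a branch of $(g')^{\beta/2}$. Then (6.1) reads $\sum_jc_jf^{(j)}\overline{f^{(N-j)}}=0$, with the $c_j$ not all zero. By polarization,
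$$\sum_jc_jf^{(j)}(z)\overline{f^{(N-j)}(w)}=0$$
for all $z,w$ near $z_0$. If $f,f',\dots,f^{(N)}$ were linearly independent, every $c_j\overline{f^{(N-j)}}$ would vanish identically, which is absurd. So $f$ solves a nontrivial linear differential equation with constant coefficients, and it extends to an entire function.

In the same way, $|(g^{-1})'|^t=|\tilde f|$ near $g(z_0)$ for an entire function $\tilde f$. By the chain rule, $f\cdot(\tilde f\circ g)$ is a unimodular constant near $z_0$.

Let $W$ be the largest open disc centred at $z_0$ on which $f$ has no zero. Then $g$ extends holomorphically to $W$, with $|g'|=|f|^{1/t}$, and the identity persists. Suppose $W$ is bounded. Then $g$ is bounded on $W$, so $|f|=1/|\tilde f\circ g|$ is bounded below on $W$. But $f$ has a zero on $\partial W$, a contradiction.

Thus $g$ extends to an entire function, and by symmetry so does $g^{-1}$. The extensions are inverse to each other by the identity theorem. So $g$ is an automorphism of $\mathbb C$, and is affine. ∎

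**Proposition 6.3.** *All jets occur.*

*Proof.* Suppose some jet is missing. Work in one fixed chart $(U',F')$. By Lemma 6.2, every $\varphi\in\mathcal G$ acts in this chart as a contracting similarity, which we still call $\varphi$.

Transfer Lemma 5.2 from the chart of $\varphi$ by the similarity of Lemma 6.2, which preserves $E$. After multiplying by a constant, we obtain a closed $s$-regular set $Z_\varphi$ and a continuous function $V_\varphi$ on $\mathbb R^n$ with
$$\varphi(Z_\varphi)=Z_\varphi,\qquad Z_\varphi\cap U'=F',\qquad\Delta V_\varphi=\mathcal H^s|_{Z_\varphi},\qquad\{V_\varphi=0\}=Z_\varphi .$$
If $E$ is a hyperplane, the formula for $\widehat V$ shows that $V_\varphi$ is even under reflection in $E$.

Let $\varphi,\psi\in\mathcal G$. The difference $V_\varphi-V_\psi$ is harmonic in $U'$ and vanishes on $F'$. By (T) and analyticity, it vanishes on $E$ near a point of $F'$. If $E$ is a hyperplane, its normal derivative vanishes there too, by evenness. In either case $V_\varphi=V_\psi$ on an open ball of $\mathbb R^n$.

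The complement of $Z_\varphi\cup Z_\psi$ is connected and dense. So $V_\varphi=V_\psi$ everywhere, by unique continuation. Thus all the $Z_\varphi$ are one set $Z$, which is invariant under every $\varphi\in\mathcal G$ and its inverse.

Let $a$ and $b$ be the fixed points of $\varphi$ and $\psi$. Translate so that $a=0$. Let $X$ and $Y$ be the linear parts of $\varphi^m$ and $\psi^m$. Then
$$\varphi^m\psi^m\varphi^{-m}\psi^{-m}(x)=Xb-XYb+XYX^{-1}b+XYX^{-1}Y^{-1}(x-b).$$
Let $m\to\infty$ along a sequence for which the orthogonal parts of both $X$ and $Y$ tend to $I$. The right side tends to $x-b$. In the original coordinates, this gives $Z+(a-b)\subset Z$. Exchanging $\varphi$ and $\psi$ gives equality.

The group $\Lambda=\{v:Z+v=Z\}$ is closed, and the fixed points are dense in $F'$. Hence $F'\subset a+\Lambda\subset Z$, and so $F'=(a+\Lambda)\cap U'$. A closed subgroup of $\mathbb R^n$ is a submanifold, so $F'$ has integer dimension. This contradicts $n-2<s<n-1$. ∎

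## 7. The case where all jets occur

Work in the chart $(U',F')$ of one $\varphi\in\mathcal G$, with the notation of Lemma 5.2. In this section all variables range over $E$, and all derivatives are taken along $E$. The function $\Gamma$ is still the fundamental solution of $\mathbb R^n$.

Let $\mathcal K$ be the space of kernels on $E\setminus\{0\}$ of the form
$$\kappa(z)=|z|^{3-n}\,\Theta(z/|z|)+(v\cdot z)\log|z|.$$
Here $\Theta$ is smooth and odd on the unit sphere of $E$, $v\in E$, and $v=0$ if $n\ge3$.

Fix distinct points $a,b\in\widehat F$, and define
$$I(\kappa)=\int\big[\kappa(b-y)-\kappa(a-y)-\nabla\kappa(a-y)\cdot(b-a)\big]\,d\widehat\mu(y).$$
On bounded sets the integrand is $O(1+|\Gamma(a-y)|+|\Gamma(b-y)|)$. At infinity it is $O(|y|^{1-n})$. Since $n-2<s<n-1$, the integral converges absolutely, and
$$|I(\kappa)|\le C_{a,b}\,(\|\Theta\|_{C^2}+|v|).\tag{7.1}$$

**Lemma 7.1.** *Let $p$ be a homogeneous polynomial of degree $k\ge1$, and let $|\gamma|=k-1$. Then $\kappa=\partial^\gamma(p\Gamma)$ belongs to $\mathcal K$, and $I(\kappa)=0$.*

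*Proof.* Parity and homogeneity give $\kappa\in\mathcal K$.

Put $N=k+1$. Choose admissible functions $R_i$ whose $N$-jets at $0$ form a basis of all $N$-jets on $E$. Their jets form a basis at every point of $E\cap W$, for some small ball $W\subset U'$ centred at $0$. So there are smooth functions $c_i$ on $E\cap W$ such that
$$\sum_ic_i(x)R_i(y)=p(x-y)+e(x,y),$$
where $e$ is smooth and $e(x,y)=O(|x-y|^{N+1})$.

Take $\chi\in C_c^\infty(W)$, nonnegative and equal to $1$ near $0$. Put $\sigma=\chi\widehat\mu$ and $T=(p\Gamma)*\sigma$. By (F4), $T$ is $C^k$ on $E$. Moreover,
$$T(x)=\sum_ic_i(x)\,\big(\Gamma*(R_i\sigma)\big)(x)-\int e(x,y)\Gamma(x-y)\,d\sigma(y).$$
The last integral is $C^{k+1}$ by (F4). Since $R_i$ is admissible, $\Gamma*(R_i\sigma)$ agrees on $F'$, near $0$, with a function harmonic in a neighbourhood of $0$ in $\mathbb R^n$. Therefore $T$ agrees on $F'$, near $0$, with a $C^{k+1}$ function $h$.

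By (T), the derivatives of $T$ and $h$ up to order $k$ agree on $F'$ near $0$. So the function $S=\partial^\gamma T=\kappa*\sigma$ and its gradient agree there with the $C^2$ function $\partial^\gamma h$ and its gradient. Hence
$$S(x')-S(x)-\nabla S(x)\cdot(x'-x)=O(|x'-x|^2)\qquad(x,x'\in F'\text{ near }0).$$

Take $x=A^ma$ and $x'=A^mb$, and put $\kappa_m=\kappa\circ O^m$. We have $\kappa\circ A^m=\lambda^{m(3-n)}\kappa_m$, up to a linear function when $n=2$. A linear function contributes nothing to a first-order Taylor remainder. A change of variables therefore gives
$$\lambda^{m(1+\alpha)}\int\big[\kappa_m(b-y)-\kappa_m(a-y)-\nabla\kappa_m(a-y)\cdot(b-a)\big]\chi(A^my)\,d\widehat\mu(y)=O(\lambda^{2m}).$$
Since $\alpha<1$, the integral tends to $0$. Along a return sequence it tends to $I(\kappa)$, by dominated convergence. ∎

**Lemma 7.2.** *$I(\kappa)=0$ for every $\kappa\in\mathcal K$.*

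*Proof.* For $l\ge1$, let $\mathcal S_l$ be the span of the functions $\partial^\gamma(p\Gamma)$ on $E\setminus\{0\}$, where $p$ is homogeneous of degree $|\gamma|+l$. Then $\partial_i\mathcal S_{l+1}\subset\mathcal S_l$. By Lemma 7.1, $I$ vanishes on $\mathcal S_1$.

We claim that, for all $j\ge1$ and $l\ge1$,
$$q(z)\,|z|^{2-n-2j}\in\mathcal S_l\quad\text{for every homogeneous polynomial }q\text{ of degree }2j+l.\tag{7.2}$$
It suffices to treat $q=z_i\tilde q$ with $\tilde q$ homogeneous. For $j=1$, use
$$\partial_i(\tilde q\,\Gamma)-(\partial_i\tilde q)\,\Gamma=c\,z_i\tilde q\,|z|^{-n},\qquad c\ne0.$$
To pass from $j$ to $j+1$, use
$$\partial_i\big(\tilde q\,|z|^{2-n-2j}\big)-(\partial_i\tilde q)\,|z|^{2-n-2j}=(2-n-2j)\,z_i\tilde q\,|z|^{-n-2j}.$$
In both identities the first term on the left lies in $\partial_i\mathcal S_{l+1}$ and the second in $\mathcal S_l$. This proves (7.2).

Taking $l=1$, we see that $\mathcal S_1$ contains $|z|^{3-n}\Theta(z/|z|)$ for every odd polynomial $\Theta$. Odd polynomials are $C^2$-dense among the smooth odd functions on the sphere. If $n=2$, then $\mathcal S_1$ also contains every $(v\cdot z)\log|z|$. The lemma now follows from (7.1). ∎

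**Lemma 7.3.** *The integral of $\widehat V$ over the segment $[a,b]$ is zero.*

*Proof.* Choose orthonormal coordinates $z=(z_1,z')$ in $E$ such that $b-a=\ell e_1$ with $\ell>0$. Put $x_t=a+te_1$. For $\kappa\in\mathcal K$, the fundamental theorem of calculus gives
$$I(\kappa)=\int_0^\ell\!\!\int\big[\partial_1\kappa(x_t-y)-\partial_1\kappa(a-y)\big]\,d\widehat\mu(y)\,dt.\tag{7.3}$$
Points $y\in[a,b]$ cause no difficulty. If $n\ge3$, they form a $\widehat\mu$-null set, since $s>1$. If $n=2$, then $\kappa$ is locally absolutely continuous on the $z_1$-axis.

If $\partial_1\kappa=\Gamma$, the right side of (7.3) equals $\int_0^\ell\widehat V(x_t)\,dt$, because $\widehat V(a)=0$. When $\dim E=1$, the kernel $\frac1{2\pi}(z\log|z|-z)$ lies in $\mathcal K$ and has this property, and we are done.

When $\dim E\ge2$, consider the primitive
$$\kappa_*(z)=\int_0^{z_1}\Gamma(t,z')\,dt\qquad(z'\ne0).$$
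It is odd, but it is singular on the $z_1$-axis, so we cut it off there. Write $\kappa_*=\kappa^0+\kappa^1$, where $\kappa^0=0$ if $n\ge3$, and
$$\kappa^0=\frac{z_1\log|z|-z_1}{2\pi},\qquad\kappa^1=\frac{z_2\arctan(z_1/z_2)}{2\pi}\qquad\text{if }n=2.$$
In all cases $\kappa^1$ is odd, homogeneous of degree $3-n$, and smooth off the axis.

Fix a smooth function $\eta$ with $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$. For small $\varepsilon>0$, put
$$\eta_\varepsilon(z)=\eta\Big(\frac{|z'|}{\varepsilon|z|}\Big),\qquad\kappa_\varepsilon=\kappa^0+\eta_\varepsilon\kappa^1\in\mathcal K.$$
The error
$$w_\varepsilon=\partial_1\kappa_\varepsilon-\Gamma=(\eta_\varepsilon-1)\,\partial_1\kappa^1+\kappa^1\,\partial_1\eta_\varepsilon$$
is smooth on $E\setminus\{0\}$ and is supported in the cone $C_\varepsilon=\{|z'|\le2\varepsilon|z|\}$. We have the following bounds.

- If $n\ge3$, then $\partial_1\kappa^1=\Gamma$. If $n=2$, then $\partial_1\kappa^1=z_2^2/(2\pi|z|^2)$. In both cases $|\partial_1\kappa^1|+|z||\partial_1^2\kappa^1|\lesssim\varepsilon^{3-n}|z|^{2-n}$ on $C_\varepsilon$.
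- For $j=1,2$ we have $|\partial_1^j\eta_\varepsilon|\lesssim|z|^{-j}$, uniformly in $\varepsilon$. These derivatives are supported where $|z'|\approx\varepsilon|z|$.
- Where $|z'|\approx\varepsilon|z|$, we have $|\kappa^1|\lesssim(\varepsilon|z|)^{3-n}\log(1/\varepsilon)$. The logarithm is needed only for $n=3$.

Together they give
$$|w_\varepsilon(z)|+|z|\,|\partial_1w_\varepsilon(z)|\lesssim\varepsilon^{3-n}\log(1/\varepsilon)\,|z|^{2-n}\,\mathbf 1_{C_\varepsilon}(z).$$

For $x\in E$, the set $(x-C_\varepsilon)\cap B(x,r)$ is covered by $O(1/\varepsilon)$ balls of radius $\varepsilon r$. So its $\widehat\mu$-measure is $O(\varepsilon^{s-1}r^s)$. Sum over dyadic annuli, using $0<\alpha<1$ and $(3-n)+(s-1)=\alpha$. We obtain, uniformly in $x\in E$,
$$\int_{|x-y|\le3\ell}|w_\varepsilon(x-y)|\,d\widehat\mu(y)+\ell\int_{|x-y|\ge\ell}|\partial_1w_\varepsilon(x-y)|\,d\widehat\mu(y)\lesssim\ell^\alpha\varepsilon^\alpha\log(1/\varepsilon).\tag{7.4}$$

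By Lemma 7.2, $I(\kappa_\varepsilon)=0$. So (7.3) gives
$$\int_0^\ell\widehat V(x_t)\,dt=-\int_0^\ell\!\!\int\big[w_\varepsilon(x_t-y)-w_\varepsilon(a-y)\big]\,d\widehat\mu(y)\,dt .$$
For $|y-a|\le2\ell$, estimate the two terms separately by the first part of (7.4). For $|y-a|>2\ell$, write their difference as $\int_0^t\partial_1w_\varepsilon(x_{t'}-y)\,dt'$ and use the second part. The right side is then $O(\ell^{1+\alpha}\varepsilon^\alpha\log(1/\varepsilon))$. Let $\varepsilon\to0$. ∎

*Proof of Theorems 5.1 and 1.2.* Suppose a model exists with $n-2<s<n-1$. By Proposition 6.3 all jets occur, so Lemma 7.3 applies to any two points $a,b\in\widehat F$. The function $\widehat V$ is continuous and nonnegative, with zero set $\widehat F$. Hence $[a,b]\subset\widehat F$. So $\widehat F$ is convex and has integer dimension, a contradiction. This proves Theorem 5.1.

Now suppose that (b) fails for $K$. Proposition 3.1 gives a solution of (3.1). Theorem 5.1 forces $s\ge n-1$, and Proposition 4.1 gives (a). ∎

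## 8. Proof of Corollary 1.3

All the sets listed are $s$-regular. See [PU] for repellers, [PRSS] and [AKT] for self-conformal sets, and [Su] for limit sets. We check Definition 1.1.

**Repellers and limit sets.** Call a conformal map $\varphi$ on a domain $W$ a *symmetry* if $\varphi^{-1}(K)=K\cap W$. Local inverse branches of the iterates of the expanding map are symmetries, and so are elements of the Kleinian group. Both classes have the following standard properties [PU, Su].

- By expansion and bounded distortion, there is $\delta>0$ such that each ball $B(x,r)$, with $x\in K$ and $r\le\operatorname{diam}K$, contains $\varphi(B(y,\delta))$ for some $y\in K$ and some symmetry $\varphi$ on $B(y,\delta)$ with $|\varphi'|\approx r$.
- By mixing, or by minimality of the group action, the images of any $x_0\in K$ under symmetries are dense in $K$.

Choose finitely many symmetries $g_i$, defined near $x_0$, such that the points $g_i(x_0)$ are $\delta/2$-dense in $K$. Choose a ball $B$ centred at $x_0$, so small that each $g_i$ is defined near $\overline B$ and $\operatorname{diam}g_i(B)<\delta/2$. Every ball $B(y,\delta)$ with $y\in K$ contains some $g_i(B)$. The maps $\varphi\circ g_i$ then satisfy Definition 1.1.

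This proves item 1. A Cantor repeller is a totally disconnected mixing expanding repeller of positive dimension. So (a) cannot hold for it, and the conjecture follows.

For item 3, suppose that a limit set satisfies (a). Choose a loxodromic element whose attracting fixed point lies in $K\cap B$, and conjugate it to a linear contraction $A$. The finite part of the conjugated limit set is $A$-invariant and is a smooth hypersurface near $0$. Applying $A^{-m}$ along a return sequence shows that it equals its tangent hyperplane at $0$. So $K$ is a round sphere.

**Self-conformal sets.** Here $K=\bigcup_i\varphi_i(K)$ for finitely many conformal contractions $\varphi_i$, each mapping a bounded domain into a compact subset of it. The open set condition provides a nonempty open set $W$ whose images $\varphi_i(W)$ are disjoint subsets of $W$. By [PRSS], $W$ can be chosen to meet $K$. Also $K\subset\overline W$. Take a ball $B\Subset W$ centred on $K$.

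Write $\varphi_w$ for the composition along a word $w$. If $v\ne w$ have the same length, then $\varphi_v(K)\subset\overline{\varphi_v(W)}$ is disjoint from the open set $\varphi_w(W)$. Hence $\varphi_w^{-1}(K)\cap B=K\cap B$.

Given $x\in K$ and $r\le\operatorname{diam}K$, let $w$ be the shortest initial word of a coding of $x$ with $\operatorname{diam}\varphi_w(K\cup B)<r$. Then $\varphi_w(B)\subset B(x,r)$, and bounded distortion gives $|\varphi_w'|\approx r$ on $B$. So Definition 1.1 holds, and item 2 follows. ∎
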